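\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Cube}{\mathcal{Q}}
\newcommand{\Tree}{\mathcal{T}}
\newcommand{\ANN}{\textsf{ANN}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Halving the Exponent in Low Dimensional\\ Approximate Nearest Neighbor Search}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give faster data-structures for $(1+\eps)$-approximate nearest neighbor
search in $\RR^d$, for fixed $d$, and for data of any dimension when the
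queries lie on a $d$-dimensional flat. With linear space, the dependence of
the query time on $\eps$ drops from about $\eps^{-d/2}$ to about
$\eps^{-d/4}$, and the tradeoff between space and time improves throughout
its range. For approximate bichromatic closest pair and Euclidean minimum
spanning tree, the cost per point drops from about $\eps^{-d/4}$ to about
$\eps^{-d/8}$. The main tool is a tight incidence bound for upper envelopes,
which we derive from Plancherel's theorem.
\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ points in Euclidean space, and let $0<\eps\le 1/2$. A
\emph{$(1+\eps)$-approximate nearest neighbor} (\ANN) of a query $q$ is a
point of $P$ whose distance to $q$ is at most $1+\eps$ times the smallest such
distance. In any fixed dimension $d$, linear space and query time logarithmic
in $n$ have been available since the 1990s. What remains is the dependence on
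$\eps$. It has the form $\eps^{-\Theta(d)}$ in the known solutions, and the
constant in this exponent has been the subject of a long line of work.

\paragraph{Approximate nearest neighbor.}
Arya et al.\ \cite{AMNSW} obtained $O(n)$ space and $O(\eps^{-d}\log n)$
query time. Clarkson \cite{Cla} and Chan \cite{Cha98} reduced the factor
$\eps^{-d}$ to $\eps^{-(d-1)/2}$ by using approximations of convex bodies, at
some cost in space. At the other extreme, the approximate Voronoi diagrams of
Har-Peled \cite{Har01} and of Arya and Malamatos \cite{AM} answer a query in
$O(\log(n/\eps))$ time, with space about $n\eps^{-d}$.

\paragraph{Trading space for time.}
Arya, Malamatos and Mount \cite{AMM} interpolated between these extremes. With
near-linear space their query time is $O(\log n+\eps^{-(d-1)/2})$. Arya, da
Fonseca and Mount \cite{AFM18,AFM17a} improved the rest of the curve. Up to
factors logarithmic in $1/\eps$, they obtain
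\begin{equation}\label{eq:old}
 \text{space } O(n\eps^{-\sigma}) \text{ and query time }
 O(\log n+\eps^{-\tau}), \qquad\text{for } \sigma+\tau=d/2 .
\end{equation}
They \cite{AFM17b}, and independently Chan \cite{Cha18}, then brought the
preprocessing time close to the space. This gives approximate bichromatic
closest pairs and minimum spanning trees at a cost of about $\eps^{-d/4}$ per
point, improving on the $\eps^{-d/3}$ of Arya and Chan \cite{AC}. To our
knowledge these are the best bounds to date, apart from additive constants in
the exponents.

\paragraph{Low dimensional queries.}
Har-Peled and Kumar \cite{HK} showed that only the queries need to be low
dimensional. If they come from a subspace of doubling dimension $d$, then
$n\eps^{-O(d)}$ space gives logarithmic query time for arbitrary data. Driemel
et al.\ \cite{DHPSY} use this for clustering, and Arya et al.\ \cite{AMVX}
give space--time tradeoffs for doubling spaces. When the subspace is a flat,
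Har-Peled and Kumar reduce the problem to \ANN\ in $\RR^{d+1}$. So this case
has had the same price as the classical problem.

\paragraph{The problem.}
The exponent $d/2$ in \eqref{eq:old} comes from Dudley's theorem \cite{Dud}:
about $\eps^{-d/2}$ affine functions suffice to approximate a Lipschitz convex
function of $d$ variables, and a paraboloid needs that many. This is both the
size of a table of answers and the length of a list of candidates. The
structures behind \eqref{eq:old} choose between the table and the list. We ask
whether Dudley's bound really is the cost of searching.

\paragraph{Our results.}
It is not. Fix $d$ and any $\gamma>0$. Let the data lie in a Euclidean space of
any dimension and the queries on a $d$-dimensional flat. This includes
ordinary \ANN\ in $\RR^d$.
\begin{itemize}
\item[(A)] With $O(n)$ space, a query takes $O(\log n+\eps^{-d/4-\gamma})$
 time (Theorem~\ref{thm:linear}).
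\item[(B)] With $O(n\eps^{-\sigma-\gamma})$ space, a query takes
 $O(\log n+\eps^{-\tau-\gamma})$ time, provided that
 \[
  \sigma+\tau=d/4 \text{ and } \sigma\le\tau, \qquad\text{or}\qquad
  \sqrt\sigma+\sqrt\tau=\sqrt{d/2}.
 \]
 In the second case the preprocessing time is
 $O(n\log n+n\eps^{-\sigma-\gamma})$ (Theorem~\ref{thm:tradeoff}).
\item[(C)] A $(1+\eps)$-approximate bichromatic closest pair can be found in
 $O(n\log n+n\eps^{-d/8-\gamma})$ time. A $(1+\eps)$-approximate minimum
 spanning tree costs a further factor of $\log^2n$
 (Corollary~\ref{cor:apps}).
\end{itemize}
The following table compares the bounds, ignoring $\gamma$ and additive
constants in the exponents.
\begin{center}
\begin{tabular}{l|c|c}
 & Previous & Here\\ \hline
 Query time with space $n$ & $\eps^{-d/2}$ & $\eps^{-d/4}$\\
 Query time with space $n\eps^{-d/8}$ & $\eps^{-3d/8}$ & $\eps^{-d/8}$\\
 Query time with space $n\eps^{-9d/32}$ & $\eps^{-7d/32}$ & $\eps^{-d/32}$\\
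 Closest pair and spanning tree, per point & $\eps^{-d/4}$ & $\eps^{-d/8}$
\end{tabular}
\end{center}
All the algorithms are deterministic.

\paragraph{Technique.}
As in earlier work, the problem reduces to evaluating the upper envelope of a
set of affine functions. At accuracy $\eta$, we group together queries that
behave alike, and we do the same for functions. The groups are essentially
Macbeath regions, or equivalently balls in the Hilbert metric. Their use in
data-structures is due to Arya, da Fonseca and Mount \cite{AFM17a}; see also
\cite{AbM}. It is known that about $\eta^{-d/2}$ groups suffice on either side,
and our volume estimates follow the idea of pairing a region with its polar
\cite{AAFM}.

The new fact is that the number of \emph{pairs}, consisting of a group of
queries and a group of functions that is nearly optimal for it, is also only
$O(\eta^{-d/2})$ (Theorem~\ref{thm:inc}). Hence the queries that face many
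candidates are few, and we can afford to tabulate them. This gives (A). For
(B), we view the pairs as the edges of a sparse bipartite graph. For each edge
we either copy the functions, which costs space, or let the query branch, which
costs time. The choice is made by comparing degrees, as in algorithms for
sparse graphs \cite{AYZ}.

\paragraph{Organization.}
Section~\ref{sec:prelim} sets up the envelope problem and, as a warm-up,
reduces \ANN\ to it. Section~\ref{sec:inc} proves the incidence bound, and
Section~\ref{sec:split} turns it into a divide and conquer step. The linear
space structure is in Section~\ref{sec:linear}, and the tradeoff and its
applications are in Section~\ref{sec:faster}. We conclude in
Section~\ref{sec:concl}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Problem and Model}

\paragraph{The problem.}
We are given $n$ points in $\RR^D$, and a $d$-dimensional affine subspace that
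contains all queries. A query is specified by its $d$ coordinates in an
orthonormal frame of the subspace. Following \cite{HK}, we replace each data
point by the $d$ coordinates of its projection, followed by its distance to the
subspace. This takes $O(nD)$ time, which we omit from the bounds, and it
preserves all distances to queries. From now on $P\subseteq\RR^{d+1}$, and the
last coordinate of every query is zero.

\paragraph{Model.}
We work in the real RAM with the floor and logarithm functions, as is usual for
quadtrees. The dimension $d\ge1$ and the parameter $\gamma>0$ are constants,
and the $O(\cdot)$ notation hides factors that depend on them. We use two
standard structures. Each takes $O(n)$ space, is built in $O(n\log n)$ time,
and answers a query in $O(\log n)$ time. The first returns a $2$-\ANN\
\cite{AMNSW}. The second is the compressed quadtree \cite{Har11}. Given a cell
of a dyadic grid, it returns a point of $P$ in the cell or reports that there
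is none.

\paragraph{Envelopes.}
Let $\Cube=[-1,1]^d$. An \emph{instance} is a finite nonempty family $F$ of
affine functions $\ell(x)=\ip gx+g_0$ on $\Cube$, all of whose coefficients lie
in $[-1,1]$. We write
\[
 f(x)=\max_{\ell\in F}\ell(x) \qquad\text{and}\qquad
 \gap(x,\ell)=f(x)-\ell(x)\in[0,2(d+1)].
\]
A function is \emph{optimal} at $x$ if its gap at $x$ is zero. A data-structure
for $F$ has \emph{error} $\delta$ if, given any $x\in\Cube$, it returns an
$\ell\in F$ with $\gap(x,\ell)\le\delta$.

\subsection{Warm-up: From nearest neighbors to envelopes}

Reductions of the following kind are standard \cite{AMM,AFM18}. We skip most
scales, so as to keep the total size linear.

\begin{lemma}\label{lem:reduce}
There is a $\delta=\Omega(\eps^{1+2\gamma})$ for which the following holds. In
$O(n\log n)$ time one can compute instances with $O(n)$ functions in total, and
an auxiliary structure of size $O(n)$. Using them, a $(1+\eps)$-\ANN\ query
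takes $O(\log n)$ time, plus $O(1)$ queries with error $\delta$ on the
instances.
\end{lemma}

\begin{proof}
Let $\beta=2^{\lceil\gamma\log_2(1/\eps)\rceil}$, and consider the nested grids
of side $\beta^i$, for $i\in\mathbb Z$. Let $J=O(1)$ be the least integer with
$\beta^{J-1}\ge4\sqrt{d+1}/\eps$. For a grid cell $\Box$ of side $s$, let
$P_\Box$ contain one point of $P$ from each nonempty subcell of side
$s/\beta^J$.

For a nonempty cell, consider the number of its nonempty children minus one.
These numbers sum to at most $n-1$ over all cells. The quantity $|P_\Box|-1$ is
their sum over the top $J$ levels of the subtree of $\Box$. Hence
$\sum_\Box(|P_\Box|-1)\le Jn$, and the sets with $|P_\Box|\ge2$ have total size
$O(n)$. We read these sets off the compressed quadtree and keep them in a
dictionary.

Let $\Box$ have center $z$ and side $s$, with $|z_{d+1}|\le 3s/2$; other cells
will not be used. Write a query as $q=(z_1+2sx_1,\dots,z_d+2sx_d,0)$. The
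instance of $\Box$ consists of the functions
\[
 \ell_p(x)=\frac{\|q-z\|^2-\|q-p\|^2}{(d+2)s^2}
 =\frac{2\ip{q-z}{p-z}-\|p-z\|^2}{(d+2)s^2},\qquad p\in P_\Box .
\]
They are affine in $x$, and their coefficients lie in $[-1,1]$. Set
$\delta=\eps/(4(d+2)\beta^2)$.

Given $q$, let $p^*$ be its nearest neighbor and let $r^*=\|q-p^*\|$. Compute
an $r$ with $r^*\le r\le2r^*$ using a $2$-\ANN. If $r=0$ we are done. Otherwise
take the grid side $s$ with $r\le s<\beta r$. At most $3^{d+1}$ cells of this
grid meet the ball of radius $r$ around $q$, and for each of them
$x\in\Cube$. If such a cell is in the dictionary, query its instance. If not,
take any point of $P$ in it. Return the closest of the points found.

Consider the cell that contains $p^*$. Let $p'$ be the representative of the
subcell of $p^*$, or the point taken from the cell if it is not in the
dictionary. Then $\|p'-p^*\|\le\sqrt{d+1}\,s/\beta^J\le\eps r^*/2$. The point
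$p$ found for this cell satisfies
\[
 \|q-p\|^2\le\|q-p'\|^2+(d+2)\delta s^2
 \le\bigl((1+\eps/2)^2+\eps\bigr)(r^*)^2\le(1+\eps)^2(r^*)^2 .\qedhere
\]
\end{proof}

\subsection{Similarity}

Let $R=d+2$. For an instance $F$ and a \emph{scale} $0<\eta\le1$, we associate
vectors in $\RR^R$ with points and with functions:
\[
 a(x)=(1,x,f(x)),\qquad b(\ell)=(\eta-g_0,-g,1).
\]
Their inner product is $w_\eta(x,\ell)=\gap(x,\ell)+\eta$.

\begin{definition}
Let $B\subseteq\RR^R$. Two vectors $a,a'$ that have positive inner products
with all of $B$ are \emph{$L$-similar over $B$} if
$1/L\le\ip ab/\ip{a'}b\le L$ for all $b\in B$. A family of vectors is
\emph{separated over $B$} if no two of its members are $2$-similar over $B$.
\end{definition}

We apply these terms to points and functions through their vectors. Thus two
points are $L$-similar at scale $\eta$ if their values of $w_\eta$ agree within
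a factor of $L$ for every $\ell\in F$. Two functions are $L$-similar at scale
$\eta$ over $\Gamma\subseteq\Cube$ if the same holds for every $x\in\Gamma$.
Similarity at one scale implies similarity at every larger scale, and
separation over a set implies separation over every superset.

\begin{lemma}\label{lem:pack}
Suppose that $a_1,\dots,a_N$ are all $L$-similar to $a_0$ over $B$, and that no
two of them are $(1+\zeta)$-similar. Then $N\le(1+2L^2/\zeta)^R$.
\end{lemma}

\begin{proof}
On the span of these vectors consider the seminorm
$\|z\|=\sup_{b\in B}|\ip zb|/\ip{a_0}b$. We have $\|a_i\|\le L$, and
$\|a_i-a_j\|>\zeta/L$ for distinct $i,j\ge1$. In the quotient normed space,
whose dimension is at most $R$, the balls of radius $\zeta/(2L)$ around the
$a_i$ are disjoint. They lie in a ball of radius $L+\zeta/(2L)$, and comparing
volumes gives the claim.
\end{proof}

\section{Counting Near Incidences}\label{sec:inc}

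Here we bound the number of pairs with a small gap between a separated set of
points and a separated set of functions. We thicken each vector into a box, and
then count the pairs with an integral inequality.

\subsection{A one-sided inequality}

The calculation below is the one behind the $L^2$ smoothing estimate for the
Radon transform. The hypothesis that all inner products are nonnegative is what
allows us to cancel the low frequencies.

\begin{lemma}\label{lem:fourier}
Let $u,v\ge0$ be bounded measurable functions on $\RR^R$ with bounded support.
Suppose that $\ip z{z'}\ge0$ whenever $u(z)v(z')>0$. Then, for every $t>0$,
\[
 \iint_{\ip z{z'}\le t}u(z)v(z')\,dz\,dz'
 =O\bigl(t^{R/2}\,\|u\|_2\,\|v\|_2\bigr).
\]
\end{lemma}

\begin{proof}
Fix a smooth function $\chi\ge0$ on $\RR$ that equals $1$ on $[0,1]$ and
vanishes outside $[-1,2]$. Write $\chi(y)=\int\hat\chi(s)e^{isy}\,ds$, where
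$\hat\chi$ is bounded and decays rapidly. Define
\[
 \kappa(y)=\sum_{j=0}^R(-1)^j\binom Rj\chi(y+3j)
 =\int\hat\chi(s)\,(1-e^{3is})^R\,e^{isy}\,ds .
\]
For $y\ge0$ only the term $j=0$ survives, so $\kappa(y)=\chi(y)$. The integral
in the statement is therefore at most
\[
 \iint u(z)v(z')\,\kappa\bigl(\ip z{z'}/t\bigr)\,dz\,dz'
 =\int\hat\chi(s)\,(1-e^{3is})^R\,I(s)\,ds,
\]
where $I(s)=\iint u(z)v(z')e^{is\ip z{z'}/t}\,dz\,dz'$. Let
$\hat v(\xi)=\int v(z')e^{i\ip\xi{z'}}dz'$. Then
$I(s)=\int u(z)\,\hat v(sz/t)\,dz$. By the Cauchy--Schwarz inequality and
Plancherel's theorem,
\[
 |I(s)|\le(2\pi t/|s|)^{R/2}\,\|u\|_2\,\|v\|_2 .
\]
Finally, $|1-e^{3is}|\le\min(2,3|s|)$. Hence
$\int|\hat\chi(s)|\,|1-e^{3is}|^R\,|s|^{-R/2}\,ds$ is a finite constant that
depends only on $R$.
\end{proof}

\subsection{Thickening vectors into boxes}

\begin{lemma}\label{lem:boxes}
Let $B\subseteq\RR^R$ be a compact spanning set whose vectors have coordinates
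of size $O(1)$. Let $a_1,\dots,a_N$ be separated over $B$, with
$\ip{a_i}b\ge\eta/2$ for all $i$ and all $b\in B$. Suppose that one fixed
coordinate equals $1$ in all the $a_i$. Then there are disjoint closed
parallelepipeds $U_1,\dots,U_N$ such that:
\begin{itemize}
\item[(A)] $\frac34\ip{a_i}b\le\ip zb\le\frac54\ip{a_i}b$ for all $z\in U_i$
 and $b\in B$.
\item[(B)] $\sum_i1/\vol(U_i)=O(\eta^{-(R-1)})$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $i$. Among the vectors $b/\ip{a_i}b$, for $b\in B$, choose $b_1,\dots,b_R$
that maximize $\Delta_i=|\det(b_1,\dots,b_R)|$. This maximum is positive. By
Cramer's rule, every $b/\ip{a_i}b$ is a linear combination of $b_1,\dots,b_R$
with coefficients in $[-1,1]$. Define
\[
 U_i=\Bigl\{z : |\ip{z-a_i}{b_h}|\le\tfrac1{4R}\text{ for all }h\Bigr\},
 \qquad
 D_i=\Bigl\{\sum_ht_hb_h : 1\le t_h\le2\Bigr\}.
\]
Their volumes are $(2R)^{-R}/\Delta_i$ and $\Delta_i$. Property (A) follows
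from the bound on the coefficients. If $U_i$ met $U_j$, then (A) would make
$a_i$ and $a_j$ $(5/3)$-similar, so the boxes are disjoint. For (B) it suffices
to show that $\sum_i\vol(D_i)=O(\eta^{-(R-1)})$. Note that every $y\in D_i$
satisfies $\ip{a_i}y\le2R$, and $\ip{a_j}y\ge0$ for all $j$.

First we bound the overlap. Let $y\in D_i\cap D_j$ and $b\in B$. The vector
$y-b/\ip{a_i}b$ is a nonnegative combination of the basis chosen for $i$, so
its inner product with $a_j$ is nonnegative. Hence
$\ip{a_j}b/\ip{a_i}b\le\ip{a_j}y\le2R$. By symmetry, $a_i$ and $a_j$ are
$2R$-similar. By Lemma~\ref{lem:pack}, every point lies in $O(1)$ of the sets
$D_i$.

Next we bound the volume of the union. Every $y\in\bigcup_iD_i$ has coordinates
of size $O(1/\eta)$, and satisfies $0\le\min_j\ip{a_j}y\le2R$. Adding a number
to the distinguished coordinate of $y$ adds the same number to this minimum.
So, once the other $R-1$ coordinates are fixed, the distinguished one is
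confined to an interval of length $2R$. The union has volume
$O(\eta^{-(R-1)})$.
\end{proof}

\subsection{The result}

\begin{theorem}\label{thm:inc}
Let $F$ be an instance, let $0<\eta\le1$, and let $L$ be a constant. Let
$Y\subseteq\Cube$ be a finite set of points that is separated at scale $\eta$,
and let $F'\subseteq F$ be separated at scale $\eta$ over $\Cube$. Then
$O(\eta^{-d/2})$ pairs $(x,\ell)\in Y\times F'$ have $\gap(x,\ell)\le L\eta$.
\end{theorem}

\begin{proof}
Assume that $Y$ and $F'$ are nonempty. Let $B_0$ be the fixed basis of $\RR^R$
that consists of $(d+3,0,1)$, $(d+4,0,1)$, and $(d+3,e_j,1)$ for
$j=1,\dots,d$. Since $|f|\le d+1$, the inner product of any $a(x)$ with a
vector of $B_0$ lies between $1$ and $O(1)$. Apply Lemma~\ref{lem:boxes} to the
vectors $a(x)$, $x\in Y$, whose first coordinate is $1$, with
$B=b(F)\cup B_0$. This gives boxes $U_x$.

Let $A=a(\Cube)\cup\bigcup_xU_x$. This set is compact and spanning. Its vectors
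have inner products of size $O(1)$ with $B_0$, so their coordinates are $O(1)$.
Their inner products with $b(F)$ are at least $3\eta/4$. We can thus apply
Lemma~\ref{lem:boxes} again, to the vectors $b(\ell)$, $\ell\in F'$, whose last
coordinate is $1$, with $A$ in the role of $B$. This gives boxes $V_\ell$. For
$z\in U_x$ and $z'\in V_\ell$, two uses of property (A) give
\[
 0<\ip z{z'}\le\tfrac54\ip z{b(\ell)}\le\tfrac{25}{16}\,w_\eta(x,\ell).
\]

Now set $u=\sum_x\mathbf 1_{U_x}/\vol(U_x)$ and
$v=\sum_\ell\mathbf 1_{V_\ell}/\vol(V_\ell)$. The boxes on each side are
disjoint, so property (B) says that $\|u\|_2^2$ and $\|v\|_2^2$ are
$O(\eta^{-(d+1)})$. Each pair with gap at most $L\eta$ contributes $1$ to the
integral in Lemma~\ref{lem:fourier}, taken with $t=2(L+1)\eta$. The number of
such pairs is therefore
$O\bigl(\eta^{(d+2)/2}\cdot\eta^{-(d+1)}\bigr)=O(\eta^{-d/2})$.
\end{proof}

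The bound is tight, as the tangent planes of a paraboloid show.

\section{Splitting an Instance}\label{sec:split}

Our structures are recursive, with a constant number of levels. Fix a constant
$K$, and a parameter $\eta\le1/2$ such that $1/\eta$ is an integer. In the end
$K$ will be large and $\eta$ will be about $\delta^{1/K}$. Hidden constants may
depend on $K$. We write $\poly(1/\eta)$ for $O(\eta^{-c_0})$, where the exponent
$c_0$ depends \emph{only on $d$}.

Cut $\Cube$ into disjoint half-open \emph{grid cubes} of side $\eta$, closed
along the boundary of $\Cube$.

\begin{lemma}\label{lem:split}
There is a number $E=\Theta(\eta^{-d/2})$, with $E\ge2$, for which the following
holds. Given an instance $F$, in $|F|\poly(1/\eta)$ time one can compute a
partition of $\Cube$ into \emph{cells}, each a union of grid cubes, disjoint
nonempty subsets of $F$ called \emph{clusters}, and a bipartite graph between
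cells and clusters. The graph has at most $E$ edges and no isolated vertices.
Moreover:
\begin{itemize}
\item[(A)] Every function that is optimal at a point of a cell $X$ lies in a
 cluster adjacent to $X$.
\item[(B)] If a cell $X$ is adjacent to a cluster $G$, then
 $\gap(x,\ell)=O(\eta)$ for all $x\in X$ and $\ell\in G$.
\item[(C)] A set of points that are pairwise $O(1)$-similar at scale $\eta$
 meets $O(1)$ cells.
\end{itemize}
\end{lemma}

\begin{proof}
Round the coefficients of each $\ell\in F$ towards zero to multiples of $\eta$,
obtaining $\tilde\ell$. The distinct rounded functions form an instance
$\tilde F$ of size $\poly(1/\eta)$. Let $\tilde w$ be its version of $w_\eta$.
Let $\tilde x$ be the midpoint of the grid cube containing $x$, and let
$\Gamma$ be the set of midpoints. Rounding both $x$ and $\ell$ changes a gap by
at most $(3d+2)\eta$. Hence $w_\eta(x,\ell)$ and
$\tilde w(\tilde x,\tilde\ell)$ agree within a factor of $L_0=3d+3$.

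Working in $\tilde F$ at scale $\eta$, greedily choose a maximal separated
subset of $\Gamma$, and a maximal subset of $\tilde F$ that is separated over
$\Gamma$. Call their members \emph{centers}. Assign each grid cube to a center
that is $2$-similar to its midpoint. Assign each $\ell\in F$ to a center that
is $2$-similar to $\tilde\ell$ over $\Gamma$. This defines the cells and the
clusters. If $X$ and $G$ have centers $x_X$ and $\ell_G$, then for all $x\in X$
and $\ell\in G$,
\[
 1/(4L_0)\le w_\eta(x,\ell)\,/\,\tilde w(x_X,\ell_G)\le4L_0 .
\]
Join $X$ and $G$ if $\tilde w(x_X,\ell_G)\le4L_0\eta$. Properties (A) and (B)
follow from the displayed inequality. By (A) no cell is isolated, and we discard
the isolated clusters. Theorem~\ref{thm:inc}, applied to $\tilde F$ and the
centers, bounds the number of edges.

For (C), the centers of the cells met by the set are pairwise $O(1)$-similar in
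$\tilde F$. They are also separated, so Lemma~\ref{lem:pack} applies.
\end{proof}

\paragraph{Zooming.}
Let $Z$ be a union of cells and let $F'$ be a union of clusters, such that each
of these cells is adjacent to each of these clusters. We turn $(Z,F')$ into a
new instance. Among the vertices of the grid cubes in $Z$, choose
$y_0,\dots,y_d$ that span a simplex of maximum volume. All barycentric
coordinates of the points of $Z$ then lie in $[-1,1]$. So the affine bijection
$\varphi(t)=y_0+\sum_it_i(y_i-y_0)$ satisfies $Z\subseteq\varphi(\Cube)$.

Fix $\ell_0\in F'$. By (B) and continuity, $|\ell(y_i)-\ell_0(y_i)|=O(\eta)$
for all $\ell\in F'$ and all $i$. Hence there is a constant $C\ge1$, depending
only on $d$, such that the functions
\[
 (\ell-\ell_0)\circ\varphi\,/\,(C\eta),\qquad \ell\in F',
\]
form an instance. We call it the \emph{zoom} of $(Z,F')$. It is computed in
$O(|F'|)+\poly(1/\eta)$ time. A query $x\in Z$ is passed to it as
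$\varphi^{-1}(x)$.

If $F'$ contains a function that is optimal at $x$, then zooming divides the
gaps at $x$ by exactly $C\eta$. In that case an answer with error
$O(\eta^{k-1})$ in the zoom has error $O(\eta^k)$ in $F$.

\paragraph{Tables.}
The next lemma is essentially known \cite{AFM17b,Cha18}, and so is the idea of
pruning before each subdivision. We include the short proof in our terms.

\begin{lemma}\label{lem:table}
For $0\le k\le K$, an instance with $m$ functions has a data-structure with
error $O(\eta^k)$ and query time $O(1)$. Its space and preprocessing time are
$(m+E^k)\poly(1/\eta)$.
\end{lemma}

\begin{proof}
We first compute a \emph{$k$-kernel}, that is, a subfamily of at most $E^k$
functions whose maximum is at least $f-O(\eta^k)$ throughout $\Cube$. For $k=0$
take any one function. Otherwise split the instance. For each cluster, zoom into
it together with the union of its adjacent cells, and take a $(k-1)$-kernel.
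The union of these is a $k$-kernel by (A). Each function takes part in at most
one subproblem per level, so the time is $m\poly(1/\eta)$.

Now we build the structure. For $k=0$ store one function. Otherwise replace the
instance by a $k$-kernel and split it. For each cell, zoom into it together with
the union of its adjacent clusters, and recurse with $k-1$. A query finds its
cell by looking up its grid cube, and follows one path. There are at most $E^j$
nodes at depth $j\ge1$, and each receives at most $E^{k-j+1}$ functions. Each
level adds $O(\eta^k)$ to the error.
\end{proof}

\section{Answering $(1+\eps)$-\ANN\ in Linear Space}\label{sec:linear}

We search a hierarchy of the functions, which takes linear space. This search
is slow only for queries at which many separated functions are nearly optimal.
Theorem~\ref{thm:inc} will show that a small part of a table serves all such
queries.

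\subsection{The construction}

Fix an instance $F$ with $m$ functions, an integer $0\le k\le K$, and a number
$T\ge1$. We round every query to the grid
$\Gamma=\Cube\cap\eta^k\mathbb Z^d$. This changes the gaps by $O(\eta^k)$.

\paragraph{The hierarchy of functions.}
Let $F_{k+1}=F$. For $j=k,\dots,0$, let $F_j$ be a maximal subset of $F_{j+1}$
that is separated at scale $\eta^j$ over $\Gamma$. Gaps are always measured
with respect to $F$. Give each member of $F_{j+1}$ a \emph{parent} in $F_j$ that
is $2$-similar to it at scale $\eta^j$ over $\Gamma$. We store $F_0,\dots,F_k$
with lists of children, in $O(m)$ space.

\paragraph{The tree of cells.}
Define a tree $\Tree$ of depth $k$ whose root has the instance $F$. A node of
depth less than $k$ splits its instance and has one child for each cell. The
instance of the child is the zoom of the cell together with the union of its
adjacent clusters. An internal node stores only the $\poly(1/\eta)$ words needed
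to route a query, and a leaf stores one of its functions.

There are at most $E^j$ nodes at depth $j$, and every query follows one path.
By Lemma~\ref{lem:split}(A), each instance on this path contains a function that
is optimal for the query. So the gaps at depth $j$ are the original gaps divided
by $(C\eta)^j$. In particular, the function in the leaf has gap $O(\eta^k)$.

A point $x\in\Gamma$ is \emph{$j$-hard} if more than $T$ functions
$\ell\in F_j$ have $\gap(x,\ell)\le2^{k+2}\eta^j$. A node of $\Tree$ at depth
$j$ is \emph{marked} if some $j$-hard point reaches it. We keep only the marked
nodes, their ancestors and their descendants.

\paragraph{Answering a query.}
The \emph{candidates} at level $0$ are the functions of $F_0$. A candidate at
level $j$ is \emph{live} if its value at $x$ is within $2^{k+1}\eta^j$ of the
largest value of a candidate at that level. If more than $T$ candidates are
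live, we stop and answer the query using $\Tree$. Otherwise the children of the
live candidates are the candidates at level $j+1$. If we complete level $k$, we
return its best candidate.

\subsection{Analysis}

\begin{lemma}\label{lem:search}
The query algorithm has error $O(\eta^k)$ and takes $T\poly(1/\eta)$ time.
\end{lemma}

\begin{proof}
Let $\ell^*$ be optimal at $x$, and let $\ell_j$ be its ancestor in $F_j$. Each
of the at most $k+1$ steps from $\ell^*$ to $\ell_j$ is a $2$-similarity at a
scale of at most $\eta^j$. Hence $\gap(x,\ell_j)\le2^{k+1}\eta^j$. By induction,
$\ell_j$ is a live candidate at every level that the search reaches. This bounds
the error if level $k$ is completed.

It also shows that every live candidate at level $j$ has gap at most
$2^{k+2}\eta^j$. So if the search stops at level $j$, then $x$ is $j$-hard. Its
whole path in $\Tree$ was then kept, and the answer has error $O(\eta^k)$.

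For the running time, all functions are $O(1)$-similar at scale $1$, so
$|F_0|=O(1)$ by Lemma~\ref{lem:pack}. Consider two children of a function in
$F_j$, where $j<k$. At some point of $\Gamma$ their gaps $y>y'$ satisfy
$y+\eta^{j+1}>2(y'+\eta^{j+1})$. Then $y-y'>\eta(y'+\eta^j)$, so the two are not
$(1+\eta)$-similar at scale $\eta^j$. All the children are $2$-similar to their
parent at this scale. By Lemma~\ref{lem:pack} there are $O(\eta^{-R})$ of them.
Thus every level has $T\poly(1/\eta)$ candidates.
\end{proof}

\begin{lemma}\label{lem:meet}
A set $Z\subseteq\Cube$ of points that are pairwise $4$-similar at scale
$\eta^j$ reaches $O(1)$ nodes of $\Tree$ at depth $j$.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. The points are also
$4$-similar at scale $\eta^{j-1}$, so they reach $O(1)$ nodes at depth $j-1$. In
the instance of such a node, the value of $w_\eta$ for a query $x$ that reaches
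it is $(\gap(x,\ell)+C^{j-1}\eta^j)/(C\eta)^{j-1}$. Since $C\ge1$, the images of
the points of $Z$ that reach the node are pairwise $4$-similar at scale $\eta$.
By Lemma~\ref{lem:split}(C), they continue to $O(1)$ children.
\end{proof}

\begin{lemma}\label{lem:marked}
The number of nodes of $\Tree$ that are kept is $O(E^k/T)$.
\end{lemma}

\begin{proof}
Fix $j$, and pick one $j$-hard point for each marked node at depth $j$. Let $Y$
be a maximal subset of the picked points that is separated at scale $\eta^j$.
Every picked point is $2$-similar to a member of $Y$. The points that are
$2$-similar to one member are pairwise $4$-similar. By Lemma~\ref{lem:meet},
there are $O(|Y|)$ marked nodes at depth $j$.

Now apply Theorem~\ref{thm:inc} to $Y$ and $F_j$, at scale $\eta^j$. Each point
of $Y$ takes part in more than $T$ of the pairs that it counts. Hence
$|Y|=O(\eta^{-jd/2}/T)=O(E^j/T)$. A marked node at depth $j$ has at most $k$
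ancestors and $O(E^{k-j})$ descendants. Summing over $j$ proves the claim.
\end{proof}

The whole structure can be built by brute force over $\Gamma$, since each $F_j$
has $\eta^{-O(K)}$ members by Lemma~\ref{lem:pack}. We have proved the
following.

\begin{lemma}\label{lem:linear}
For $0\le k\le K$ and $T\ge1$, an instance with $m$ functions has a
data-structure with error $O(\eta^k)$, query time $T\poly(1/\eta)$, and space
$O(m)+(E^k/T)\poly(1/\eta)$. The preprocessing time is $m\eta^{-O(K)}$.
\end{lemma}

\subsection{The result}

\begin{theorem}\label{thm:linear}
Fix $d$ and $\gamma>0$. Given $n$ points in a Euclidean space, a
$d$-dimensional affine subspace, and $0<\eps\le1/2$, one can build a
data-structure of size $O(n)$ that answers $(1+\eps)$-\ANN\ queries from the
subspace in $O(\log n+\eps^{-d/4-\gamma})$ time. The preprocessing time is
$O(n\log n)+n\eps^{-O(1)}$, where the exponent depends only on $d$.
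\end{theorem}

\begin{proof}
Let $\delta$ be as in Lemma~\ref{lem:reduce}. Choose
$\eta=\Theta(\delta^{1/K})$, small enough that the error $O(\eta^K)$ is at most
$\delta$. Then $E^K=\Theta(\delta^{-d/2})$.

Consider an instance with $m$ functions. If $m\le E^{K/2}$, answer queries by
scanning all of them. Otherwise use Lemma~\ref{lem:linear} with $k=K$ and
$T=E^{K/2}\eta^{-c_0}$. The space is $O(m+E^{K/2})=O(m)$. In both cases the
query time is $O(\delta^{-d/4-2c_0/K})$. Since $c_0$ does not depend on $K$, the
theorem follows by taking $K$ large and applying Lemma~\ref{lem:reduce} with a
smaller value of $\gamma$.
\end{proof}

\section{Answering $(1+\eps)$-\ANN\ Faster}\label{sec:faster}

We now allow more space. An edge $XG$ in the graph of Lemma~\ref{lem:split} can
be handled in two ways. We can copy the functions of $G$ into a subproblem for
$X$, or we can send the queries of $X$ to a subproblem for $G$. Copying is cheap
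when $G$ has small degree, and sending is cheap when $X$ has small degree. The
graph is sparse, so it has few vertices of large degree, and hence few
subproblems that belong to such vertices.

We measure the resulting gain by one of two functions of $\sigma,\tau\ge0$:
\[
 \Psi_1(\sigma,\tau)=2\sqrt{\sigma\tau},\qquad
 \Psi_2(\sigma,\tau)=
 \begin{cases}\sigma+\tau&\text{if }\sigma\le\tau,\\
 2\sqrt{\sigma\tau}&\text{if }\sigma\ge\tau.\end{cases}
\]
Both are homogeneous of degree one, and $\Psi_1\le\Psi_2\le\sigma+\tau$. The
second gives the better tradeoff, and the first allows fast preprocessing. Let
$\Psi$ be either of them.

Fix an integer $H$ with $2\le H\le K$, and let $\theta=1-1/H$. For
$\sigma,\tau>0$ put $\rho=\partial\Psi/\partial\sigma$. This equals
$\sqrt{\tau/\sigma}$ for $\Psi_1$ and $\min(1,\sqrt{\tau/\sigma})$ for $\Psi_2$.
In both cases $\partial\Psi/\partial\tau=1/\rho$. If $\sigma,\tau\ge H$, then
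decreasing one variable by at most $1$ increases the corresponding derivative by
a factor of at most $\sqrt{H/(H-1)}\le1/\theta$. So, for $0\le t\le1$,
\begin{equation}\label{eq:psi}
 \theta\Psi(\sigma-t,\tau)\ge\theta\Psi(\sigma,\tau)-\rho t,\qquad
 \theta\Psi(\sigma,\tau-t)\ge\theta\Psi(\sigma,\tau)-t/\rho .
\end{equation}

\subsection{The construction}

The input is an instance with $m$ functions, an integer $0\le k\le K$, and two
\emph{budgets} $\sigma,\tau\in[0,K]$. We use the first of the following cases
that applies.
\begin{itemize}
\item[(i)] If $k=0$, store one function.
\item[(ii)] If $\tau<H$, or if $\sigma<H$ and $\Psi=\Psi_1$, use
 Lemma~\ref{lem:table}.
\item[(iii)] If $\sigma<H$ and $\Psi=\Psi_2$, use Lemma~\ref{lem:linear} with
 $T=E^\tau$.
\item[(iv)] Otherwise split the instance and recurse with $k-1$, as described
 next.
\end{itemize}

Write the degree of a cell $X$ as $E^{c(X)}$, and the degree of a cluster $G$ as
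$E^{e(G)}$. Both exponents lie in $[0,1]$. An edge $XG$ is \emph{owned} by $G$
if $c(X)\le\rho\,e(G)$, and by $X$ otherwise. There are two kinds of children.
\begin{itemize}
\item Every cluster $G$ has a child. Its instance is the zoom of $G$ together
 with the union of the adjacent cells. Its budgets are $(\sigma,\tau-t_G)$,
 where $t_G=\min(1,\rho\,e(G))$.
\item Every cell $X$ that owns an edge has a child. Its instance is the zoom of
 $X$ together with the union of the clusters on the edges that $X$ owns. Its
 budgets are $(\sigma-s_X,\tau)$, where $s_X=\min(1,c(X)/\rho)$.
\end{itemize}

\paragraph{Answering a query.}
In case (iv) we find the cell $X$ of the query. We ask the child of $X$, if it
exists, and the child of every cluster $G$ that owns an edge $XG$. We return the
best of the answers.

\subsection{Analysis}

\begin{lemma}\label{lem:tradeoff}
The structure has error $O(\eta^k)$, query time $E^\tau\poly(1/\eta)$, and space
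\[
 \Bigl(mE^\sigma+E^{k-\theta\Psi(\sigma,\tau)}\Bigr)\,
 E^{2\sqrt{HK}}\poly(1/\eta).
\]
For $\Psi=\Psi_1$ the same expression bounds the preprocessing time.
\end{lemma}

\begin{proof}
We use induction on $k$. Only the hidden constant factors grow with $k$. Write
$\Psi$ for $\Psi(\sigma,\tau)$. Case (i) is immediate. In case (ii) we have
$\Psi\le2\sqrt{HK}$, so Lemma~\ref{lem:table} gives the bounds. In case (iii) we
have $\Psi\le\tau+H\le\tau+2\sqrt{HK}$, so Lemma~\ref{lem:linear} gives them.
Consider case (iv).

\emph{Error.} An optimal function lies in a cluster adjacent to $X$. Whichever
endpoint owns that edge, the function belongs to one of the children that are
asked. That child has error $O(\eta^{k-1})$, which becomes $O(\eta^k)$ when the
zoom is undone.

\emph{Query time.} If $G$ owns $XG$, then $t_G\ge c(X)$. At most $E^{c(X)}$ such
children are asked, so their values of $E^{\tau-t_G}$ sum to at most $E^\tau$.
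The child of $X$ contributes another $E^\tau$. The work at the node itself is
$O(E)=O(E^\tau)$.

\emph{Space.} We sum the expression in parentheses over the children. The
clusters are disjoint, their degrees sum to at most $E$, and
$t_G/\rho\le e(G)$. By \eqref{eq:psi}, the children of the clusters contribute
at most
\[
 \sum_G\Bigl(|G|\,E^\sigma+E^{k-1-\theta\Psi+e(G)}\Bigr)
 \le mE^\sigma+E^{k-\theta\Psi}.
\]
Let $m_X$ be the number of functions in the child of $X$. If $X$ owns $XG$, then
$s_X\ge e(G)$. Since $G$ has $E^{e(G)}$ edges,
\[
 \sum_Xm_XE^{-s_X}\le\sum_G|G|\,E^{e(G)}E^{-e(G)}\le m .
\]
The degrees of the cells also sum to at most $E$, and $\rho s_X\le c(X)$. By
\eqref{eq:psi}, the children of the cells contribute at most
\[
 \sum_X\Bigl(m_XE^{\sigma-s_X}+E^{k-1-\theta\Psi+c(X)}\Bigr)
 \le mE^\sigma+E^{k-\theta\Psi}.
\]
Splitting and zooming at the node itself take $m\poly(1/\eta)$ time and space.
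So the bound grows by only a constant factor per level. For $\Psi_1$, case (iii)
never occurs, and the same calculation bounds the preprocessing time.
\end{proof}

\subsection{The result}

\begin{theorem}\label{thm:tradeoff}
Fix $d$ and $\gamma>0$. Let $\sigma,\tau\ge0$ satisfy one of the conditions
\[
 \text{(a)}\ \ \sqrt\sigma+\sqrt\tau=\sqrt{d/2},\qquad\qquad
 \text{(b)}\ \ \sigma+\tau=d/4\ \text{ and }\ \sigma\le\tau .
\]
Given $n$ points in a Euclidean space, a $d$-dimensional affine subspace, and
$0<\eps\le1/2$, one can build a data-structure of size
$O(n\eps^{-\sigma-\gamma})$ that answers $(1+\eps)$-\ANN\ queries from the
subspace in $O(\log n+\eps^{-\tau-\gamma})$ time. In case (a) the preprocessing
time is $O(n\log n+n\eps^{-\sigma-\gamma})$.
\end{theorem}

\begin{proof}
Use $\Psi_1$ in case (a) and $\Psi_2$ in case (b). In both cases
$\sigma,\tau\le d/2$, and
\[
 d/2-\Psi(\sigma,\tau)=\sigma+\tau .
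\]
Let $K=H^3$, and choose $\delta$ and $\eta$ as in the proof of
Theorem~\ref{thm:linear}, so that $E^K=\Theta(\delta^{-d/2})$.

An instance with $m\le\delta^{-\tau}$ functions is scanned. For a larger
instance, apply Lemma~\ref{lem:tradeoff} with $k=K$ and budgets $2K\sigma/d$ and
$2K\tau/d$. Replacing $\theta$ by $1$ in its space bound costs a factor of at
most $E^{2K/H}$. We also have $E^{2\sqrt{HK}}=E^{2K/H}=O(\delta^{-d/H})$, and
$\poly(1/\eta)=O(\delta^{-c_0/K})$. So, up to a factor of $\delta^{-O(1/H)}$
whose exponent constant depends only on $d$, the query time is $\delta^{-\tau}$
and the space is
\[
 m\delta^{-\sigma}+\delta^{-(d/2-\Psi(\sigma,\tau))}
 =m\delta^{-\sigma}+\delta^{-\sigma-\tau}\le2m\delta^{-\sigma}.
\]
In case (a) this also bounds the preprocessing time. Take $H$ large, and apply
Lemma~\ref{lem:reduce} with a smaller value of $\gamma$.
\end{proof}

\subsection{Closest pairs and spanning trees}

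\begin{corollary}\label{cor:apps}
Fix $d$ and $\gamma>0$.
\begin{itemize}
\item[(A)] Given $n$ red and blue points in $\RR^d$, one can find a blue
 $(1+\eps)$-\ANN\ for every red point in $O(n\log n+n\eps^{-d/8-\gamma})$ time.
 This gives a $(1+\eps)$-approximate bichromatic closest pair.
\item[(B)] A $(1+\eps)$-approximate minimum spanning tree of $n$ points in
 $\RR^d$ can be computed in $O(n\log^3n+n\eps^{-d/8-\gamma}\log^2n)$ time.
\end{itemize}
\end{corollary}

\begin{proof}
For (A), use Theorem~\ref{thm:tradeoff}(a) with $\sigma=\tau=d/8$.

For (B), we run the standard approximate version of Bor\r{u}vka's algorithm. In
each round, label the components of the current forest by strings of
$O(\log n)$ bits. For each bit, color the points by that bit and apply (A) in
both directions. This gives every component an outgoing edge of length at most
$1+\eps$ times its shortest one. These edges define a directed graph on the
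components with out-degree one. Delete one edge from each cycle, and add the
remaining edges to the forest, working from the roots outwards. The number of
components is at least halved, so there are $O(\log n)$ rounds.

When the edge chosen by a component $S$ is added, $S$ is still a component.
Consider a cheapest way to complete the forest just before this step. The new
edge closes a cycle in it, and this cycle contains another edge that leaves $S$.
So the cost of a cheapest completion falls by at least the length of the
shortest edge leaving $S$. Summing over the steps, the final tree weighs at most
$1+\eps$ times the optimum.
\end{proof}

\section{Conclusions}\label{sec:concl}

Dudley's bound determines the size of an approximate envelope, but searching the
envelope is cheaper than the earlier tradeoffs suggested. The reason is that the
same bound $O(\eta^{-d/2})$ also counts the near incidences between queries and
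functions. This halves the exponent for \ANN\ in linear space, for bichromatic
closest pair and for minimum spanning trees.

We have no matching lower bound, and we do not claim that the new exponents are
optimal. Finding the right exponent for linear space is the main open problem.
It would also be good to build the structure of Theorem~\ref{thm:linear} in time
close to its size, and to replace the factors $\eps^{-\gamma}$ by
polylogarithmic ones. Finally, our proof uses the fact that squared distances to
points of a flat are affine after a common term is subtracted. We do not know
whether the bounds extend to queries on a curved $d$-dimensional manifold, or to
other norms.

\end{document}
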